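# On the Hausdorff dimension of the trajectories of a polygonal vortex filament

Claude

*Autonomous unpublished manuscript*

**Abstract.** The corners of a regular polygon moving by the binormal flow follow paths that resemble Riemann's non-differentiable function. We compute the dimension of these paths for the nonlinear flow itself, with any fixed number of sides. Every point of the filament traces a curve of Hausdorff dimension $4/3$, and the filament sweeps a surface of dimension $7/3$. We also compute the dimension of the part of a corner's path where the Hölder exponent is $\alpha$. It is $(4\alpha-2)/\alpha$ for $1/2\le\alpha\le2/3$ and $1/(3-3\alpha)$ for $2/3\le\alpha\le3/4$.

## 1. Introduction

### 1.1. Polygonal vortex filaments and Riemann's function

The binormal flow $X_t=X_x\times X_{xx}$ models a thin vortex filament parametrized by arclength $x$. For closed curves that may have corners, Jerrard and Smets [JS] use the weak formulation
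$$\frac{d}{dt}\oint V(X)\cdot T\,dx=-\oint\big(D(\operatorname{curl}V)(X)\,T\big)\cdot T\,dx,\qquad T=X_x,\quad V\in C_c^\infty(\mathbb R^3,\mathbb R^3).\tag{1.1}$$
We use the time variable $\tau=4\pi t$, write $e(y)=e^{2\pi iy}$, and set
$$\psi(x,\tau)=\sum_{n\in\mathbb Z}e(nx-n^2\tau/2),\qquad R_x(\tau)=\int_0^\tau\psi(x,v)\,dv .$$

De la Hoz and Vega [HV1, HV2] studied the regular $M$-gon with unit sides. Assuming uniqueness, they found that at $\tau=p/q$ it becomes a skew polygon with $Mq$ sides whose torsion is given by Gauss sums. Its turning angle $\varrho$ satisfies $\cos(\varrho/2)=\cos(\pi/M)^{1/q}$; see also [CH]. In their simulations, each corner follows a plane curve close to the image of $\phi(t)=\frac{i}{4\pi}R_0(4\pi t)$, a complex version of Riemann's function. Banica and Vega [BV] obtained $\phi$ rigorously as a limit of trajectories of open polygonal lines.

### 1.2. The geometry of the limit curves

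Jaffard [Ja] computed the pointwise Hölder exponent of Riemann's function, and the regularity of $R_x$ is studied in [BENV]. Chamizo and Córdoba [CC] found the Minkowski dimension of the graph of the real function.

For the image, Eceizabarrena [E] proved $1\le\dim_H\phi(\mathbb R)\le4/3$ and asked whether $4/3$ is the true value. He also proved that the image of the set of times with Hölder exponent $\alpha$ has dimension at most $(4\alpha-2)/\alpha$. Lind [Li] recently recovered the bound $4/3$ through $p$-variation, and random analogues are treated in [LLZ, Jin]. To our knowledge, no lower bound greater than $1$ has been published, either for $\phi$ or for the flow.

### 1.3. Results

Fix $M\ge3$, and let $X(x,\tau)$ be the De la Hoz–Vega evolution of the regular $M$-gon, with a corner at $x=0$. Its existence at all real times, as a solution of (1.1), is part of Proposition 1.3 below.

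**Theorem 1.1.** *For every nonempty Borel set $E\subset\mathbb R$ and every interval $I$ of positive length,*
$$\dim_H X(E\times I)=\dim_HE+\frac43 .$$
*In particular, every arc of the trajectory of every point has dimension $4/3$, and the swept surface has dimension $7/3$.*

No Diophantine condition is placed on the point. Next, let $D_\alpha$ be the set of times at which $X(0,\cdot)$ has pointwise Hölder exponent $\alpha$.

**Theorem 1.2.** *The trajectory of a corner satisfies*
$$\dim_HX(0,D_\alpha)=\begin{cases}\dfrac{4\alpha-2}{\alpha},&\frac12\le\alpha\le\frac23,\\[2mm]\dfrac1{3(1-\alpha)},&\frac23\le\alpha\le\frac34.\end{cases}$$

The proofs also apply to the linear limit. They give $\dim_HR_x(I)=4/3$ for every $x$, and the formula of Theorem 1.2 for $\phi$. Thus the multifractal bound of [E] is attained for $\alpha\le2/3$ and $\alpha=3/4$, and is strict in between.

### 1.4. Auxiliary result: increments between rational times

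Fractions are always reduced, and $p/q$, $p'/q'$ are *neighbours* if $|p'q-pq'|=1$. Define $\kappa\in(0,1/4)$ by $e^{-\pi\kappa}=\cos(\pi/M)$, and put $\ell=\sqrt{\kappa/2\pi}$. Implicit constants may depend on $M$. At a corner, $T$ means the left limit.

**Proposition 1.3.** *There is a continuous solution $X$ of (1.1), $M$-periodic in $x$ and with $|X_x|=1$, that starts from the regular $M$-gon, keeps its symmetries, and is the De la Hoz–Vega polygon at every rational time. For neighbours $\tau=p/q$ and $\tau'=p'/q'$, the following hold uniformly in $x$.*

*(a) $|T(x,\tau')-T(x,\tau)|\lesssim\min(q,q')^{-1/2}$.*

*(b) There are real-linear isometries $\mathcal N(x,\tau):\mathbb C\to T(x,\tau)^\perp$ such that, if $q/4\le q'\le4q$, then $\|\mathcal N(x,\tau')-\mathcal N(x,\tau)\|\lesssim q^{-1/2}$ and*
$$X(x,\tau')-X(x,\tau)=\ell\,\mathcal N(x,\tau)\big(R_x(\tau')-R_x(\tau)\big)+O(q^{-2})=O(q^{-3/2}).$$

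*(c) The corner moves in a plane, where its position is $\ell z(\tau)$ with $z(\tau)\in\mathbb C$. There are unimodular numbers $\nu(\tau)$ such that, if $q/4\le q'\le4q$, then $|\nu(\tau')-\nu(\tau)|\lesssim q^{-1}$ and*
$$z(\tau')-z(\tau)=\nu(\tau)\big(R_0(\tau')-R_0(\tau)\big)+O(q^{-5/2}).$$

The algebraic construction of [HV1] leaves a translation along the axis of the polygon undetermined. Equation (1.1) fixes it (Remark 5.2). We do not claim uniqueness among all weak solutions.

### 1.5. Discussion of the method

The lower bounds require control of self-intersections. A small piece of $R_x$ is a rescaled member of a family that depends analytically on a parameter $\sigma$. Averaging over $\sigma$ improves any given bound on overlaps by a fixed amount, until the exponent $4/3$ is reached. This combines transversality, as in [PS], with the use of typical scales, as in [HS]. Parameters of a similar kind appear for Weierstrass functions [RS]. A theorem of Benoist and Quint [BQ], which builds on [BFLM], lets us treat every $x$.

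Proposition 1.3 rests on an exact formula joining the polygons at neighbouring times. It uses Sym's formula [Sy] and a nonlinear Mordell integral built from the double sine function [Ru]. The idea of exact renormalization through an entire solution of a difference equation comes from Fedotov and Klopp [FK].

### 1.6. Structure of the paper

Section 2 proves both theorems from Proposition 1.3 and a separation estimate, which is established in Section 3. Section 4 solves a pair of difference equations. Section 5 uses them to prove Proposition 1.3, independently of the theorems.

## 2. The Hausdorff dimension

### 2.1. Farey intervals

A *Farey interval* has neighbouring endpoints. It is *balanced* if their denominators are within a factor $2$, and $Q(I)$ denotes the larger denominator.

If $r=p/q$ has a neighbour $p'/q'$ with $q'\ge q$, we form the *chain*
$$r_n=\frac{p'+np}{q_n},\qquad q_n=q'+nq,\qquad |r_n-r|=\frac1{qq_n},\qquad n\ge0 .$$
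The intervals $I_n$ between $r_n$ and $r_{n+1}$ are balanced, and
$$\sum_{n\ge k}q_n^{-3/2}\lesssim q^{-1}q_k^{-1/2}.\tag{2.1}$$
Apart from the endpoint $r$, the Farey interval $I$ between $r$ and $r_0$ is the union of the $I_n$. When $I$ is balanced we call these its *children*. They satisfy $Q(I_n)\ge\frac32Q(I)$.

**Lemma 2.1.** *On a balanced interval $I$, the oscillations of $X(x,\cdot)$ and $T(x,\cdot)$ are $O(Q(I)^{-3/2})$ and $O(Q(I)^{-1/2})$, uniformly in $x$.*

*Proof.* Since $X(x,r_n)\to X(x,r)$, Proposition 1.3(b) and (2.1) give $|X(x,r_n)-X(x,r)|\lesssim Q(I)^{-3/2}$. Part (a) gives $|T(x,r_n)-T(x,r)|\lesssim Q(I)^{-1/2}$. Pass to the child containing a given time, repeat, and sum the geometric series. ∎

### 2.2. Self-similarity and separation

Let $\Gamma_\theta$ consist of the matrices $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $ab$ and $cd$ even, acting by Möbius maps. For a *state* $\xi=(\zeta,y,\lambda)$ with $|\zeta|=1$, put
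$$\theta_\xi(v)=\zeta\sum_{n\in\mathbb Z}e\big(ny-(n-\lambda)^2v/2\big).$$
We identify $(\zeta,y+1,\lambda)$ with $(\zeta,y,\lambda)$, and $(\zeta,y,\lambda+1)$ with $(\zeta e(y),y,\lambda)$. The states then form a compact circle bundle $\Xi$ over $\mathbb T^2$. We write $\xi_x=(1,x,0)$. The series vanishes identically on the circle $\Xi_*$ over $(\frac12,\frac12)$.

The classical transformation law (see [Ma]) reads
$$\theta_\xi(\gamma v)=(cv+d)^{1/2}\theta_{\xi\gamma}(v),\qquad cv+d>0 .$$
Here $\xi\mapsto\xi\gamma$ is a homeomorphism that commutes with rotations of $\zeta$ and covers $(y,\lambda)\mapsto(dy+b\lambda,\,cy+a\lambda)$. It preserves $\Xi_*$.

For $u,\sigma\in[0,1]$ define, by integration by parts,
$$\Phi_{\sigma,\xi}(u)=\int_0^u(1+\sigma v)^{-3/2}\theta_\xi(v)\,dv .$$
This is jointly continuous, and Lipschitz in $\sigma$. The transformation law gives
$$R_x(gu)-R_x(g0)=d^{-3/2}\Phi_{c/d,\,\xi_xg}(u)\qquad(g\in\Gamma_\theta,\ 0\le c\le d),\tag{2.2}$$
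$$\Phi_{\sigma,\xi}(\gamma u)-\Phi_{\sigma,\xi}(\gamma0)=(d+\sigma b)^{-3/2}\Phi_{\gamma^T\sigma,\,\xi\gamma}(u)\qquad(\gamma\in\Gamma_\theta,\ 0<b,c<d).\tag{2.3}$$

A *system of size $L$* is a finite set $\mathcal A\subset\Gamma_\theta$ with $0<b,c<d$ and $L\le d\le2L$, such that the intervals $\gamma[0,1]$ are pairwise disjoint, and so are the intervals $\gamma^T[0,1]$. We identify words with matrix products. A word of length $l$ has $L^l\le d+\sigma b\le(4L)^l$. Put $\rho=L^{-3/2}$, and let $\mu$ be the law of $u=\lim\gamma_1\cdots\gamma_l0$ for independent uniform letters.

Fix $s\ge0$ and $n\ge1$. Given $\xi$ and letters $\gamma_1,\gamma_2,\dots$, set
$$\xi_i=\xi\gamma_1\cdots\gamma_i,\qquad\sigma_i=(\gamma_{i-n+1}\cdots\gamma_i)^T0 .$$
A position $i\ge n$ is *heavy* if more than $\rho^{ns}|\mathcal A|^n$ words $w$ of length $n$ satisfy
$$\big|\Phi_{\sigma_i,\xi_i}(w0)-\Phi_{\sigma_i,\xi_i}(\gamma_{i+1}\cdots\gamma_{i+n}0)\big|\le n\rho^n.\tag{2.4}$$
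Heaviness does not depend on $\zeta$.

**Proposition 2.2.** *For every small $\varepsilon>0$ there is a system with $\log L\ge1/\varepsilon$ and $|\mathcal A|\ge L^{2-\varepsilon}$ that has the following property. Let $s=4/3-\varepsilon$ and $\xi\notin\Xi_*$. For all $n\ge n_0$, the heavy positions have upper density at most $\varepsilon$, $\mu$-almost surely. One $n_0$ works for all states over irrational points of $\mathbb T^2$.*

We prove this in Section 3. To use it, we count words. Let $S$ be a set of words of length $l$. Call a position $i\le l-n$ *thin* for $w\in S$ if the words of $S$ that share their first $i$ letters with $w$ have at most $\rho^{ns}|\mathcal A|^n$ different continuations of length $n$.

**Lemma 2.3.** *If each $w\in S$ has at most $H$ positions that are not thin, then $|S|\lesssim_{\mathcal A,n}2^l\rho^{s(l-H)}|\mathcal A|^l$.*

*Proof.* For each $w$, some residue class modulo $n$ contains at most $H/n$ positions that are not thin. There are at most $n2^l$ choices for this class and those positions. Fix one choice, cut the words into blocks along the class, and multiply the numbers of possibilities. At least $(l-H)/n-2$ blocks start at thin positions. ∎

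For the rest of this section $\mathcal A$ is given by Proposition 2.2, $s=4/3-\varepsilon$, and $n$ is large. The constant $C$ is independent of $\varepsilon$.

**Lemma 2.4.** *Let $g\in\Gamma_\theta$ have $0\le c\le d$, with $d$ large in terms of $M$. Let $J$ be an interval of length $1/d$ and $B$ a ball of radius $d^{-3/2}\rho^N$. Let $S$ be the set of words $w$ of length $N$ for which there is $x\in J$ such that $X(x,gw[0,1])$ meets $B$ and $w$ has at most $2\varepsilon N$ heavy positions for $\xi_xg$. Then, uniformly in $g$,*
$$|S|\lesssim_{\mathcal A,n}\rho^{(4/3-C\varepsilon)N}|\mathcal A|^N .$$

*Proof.* The interval $g[0,1]$ is balanced. The polygon at time $g0$ has sides $1/d$ and turning angles $O(d^{-1/2})$. By Lemma 2.1, $T$ is within $O(d^{-1/2})$ of a constant on $J\times g[0,1]$. So the maps $X(\cdot,\tau)$, $\tau\in g[0,1]$, are uniformly bi-Lipschitz on $J$.

Take $w=\gamma_1\cdots\gamma_N\in S$, with $x$ as in the statement and $\tau\in gw[0,1]$ such that $X(x,\tau)\in B$. Let $i$ be a position that is not heavy, with $i_0\le i\le(1-C\varepsilon)N-i_0$ and $i_0=i_0(\mathcal A,n)$ large. Write $g_i=g\gamma_1\cdots\gamma_i$, with lower right entry $d_i$. In this range the radius of $B$ is at most $d_i^{-3/2}\rho^n$.

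Let $w'\in S$ share its first $i$ letters with $w$, and choose $(x',\tau')$ for it in the same way. Lemma 2.1 gives $|x-x'|\lesssim d_i^{-3/2}$. Applying the first paragraph to $g_i$, we get
$$X(x',\tau')-X(x,\tau')=(x'-x)\,T(x,g_i0)+O(d_i^{-2}).$$

Let $v$ and $v'$ be the continuations of length $n$ in $w$ and $w'$. The points $0$ and $v0$ are joined by finitely many balanced intervals in $[0,1]$. Their images under $g_i$ have denominators within a factor $4$ of each other, so Proposition 1.3(b) applies to them. With (2.2) and Lemma 2.1, this gives
$$X(x,\tau)-X(x,g_i0)=\ell d_i^{-3/2}\mathcal N(x,g_i0)\,\Phi_{\sigma_i,\xi_i}(v0)+O(d_i^{-3/2}\rho^n)+O_{\mathcal A,n}(d_i^{-2}).$$
Here we used $|g_i^T0-\sigma_i|\le L^{-2n}$. The same formula holds for $\tau'$ and $v'$, at the same point $x$.

Subtract and project onto $T(x,g_i0)^\perp$. We obtain
$$|\Phi_{\sigma_i,\xi_i}(v0)-\Phi_{\sigma_i,\xi_i}(v'0)|\le O(\rho^n)+O_{\mathcal A,n}(d_i^{-1/2})\le n\rho^n .$$
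Since $i$ is not heavy, it is thin. Apply Lemma 2.3, noting that $2\le\rho^{-\varepsilon}$. ∎

### 2.3. Proof of Theorem 1.1

*Upper bound.* We may assume that $I$ is bounded. Cut it at the fractions with denominator at most $N$. The resulting Farey intervals have denominators $q\le q'$ with $q'>N/2$.

On each interval of the corresponding chain, $X(x,\cdot)$ oscillates by $O(N^{-3/2})$. By (2.1), these oscillations add up to $O(q^{-1}N^{-1/2})$. So the image of the Farey interval is covered by $O(N/q)$ balls of radius $N^{-3/2}$. There are $O(q)$ such intervals for each $q\le N$, which makes $O(N^2)$ balls in total.

Since $X$ is Lipschitz in $x$, the set $X(J\times I)$ is covered by $O(r^{-4/3})$ balls of radius $r$ whenever $|J|=r\le1$. Apply this to a cover of $E$.

*Lower bound.* For $m\ge1$ let
$$\gamma^{(m)}=\begin{pmatrix}1&2\\2m&4m+1\end{pmatrix}\in\Gamma_\theta,\qquad\gamma^{(m)}[0,1]\subset\Big(\frac1{2m+1},\frac1{2m}\Big).$$
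Choose $g_0\in\Gamma_\theta$ with positive bottom row and $g_00$ interior to $I$. For large $m$, the matrix $g=g_0\gamma^{(m)}$ satisfies the assumptions of Lemma 2.4 and $g[0,1]\subset I$.

If $\dim_HE=0$, let $\varpi$ be a point mass in $E$ and put $a=0$. Otherwise take $0<a<\dim_HE$, and let $\varpi$ be a Frostman measure of exponent $a$ on $E\cap J$, for a suitable interval $J$ of length $1/d$. This measure gives no mass to the rationals.

By Proposition 2.2, there are $n$, $N_0$ and a set of pairs $(x,u)$ of positive $\varpi\times\mu$ measure on which the following holds. For every $N\ge N_0$, at most $2\varepsilon N$ of the first $N$ positions of $u$ are heavy for $\xi_xg$. Push this restricted measure forward by $(x,u)\mapsto X(x,gu)$.

Let $B$ have radius $r=d^{-3/2}\rho^N$. For each word $w$ of length $N$, the set of $x\in J$ for which $X(x,gw[0,1])$ meets $B$ has diameter $O(r)$. Lemma 2.4 therefore bounds the mass of $B$ by $O(r^{a+4/3-C\varepsilon})$. The mass distribution principle finishes the proof. ∎

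### 2.4. Proof of Theorem 1.2

Call $p/q$ *even* if $pq$ is even, and *odd* otherwise. We use the asymptotics of [Du] and [E, Section 6]: for $|h|\le q^{-2}$,
$$R_0(p/q+h)-R_0(p/q)=2\epsilon_\pm|h|^{1/2}q^{-1/2}+O(q^{3/2}|h|^{3/2}).\tag{2.5}$$
Here $\epsilon_\pm$ depends on $p/q$ and the sign of $h$. It is unimodular for even fractions and zero for odd ones.

**Lemma 2.5.** *Consider a chain at $r=p/q$.*

*(i) If $r$ is odd, then $|z(r_k)-z(r)|\lesssim q_k^{-3/2}$.*

*(ii) There is $K=K(M)$ such that, if $r$ is even, $l-k\ge K$ and $q_l\le(1+1/K)q_k$, then $|z(r_l)-z(r_k)|\gtrsim(l-k)q_k^{-3/2}$.*

*Proof.* For (i), sum Proposition 1.3(c) along the chain, and sum by parts. We have $|\nu(r_{n+1})-\nu(r_n)|\lesssim q_n^{-1}$ and $|R_0(r_n)-R_0(r)|\lesssim q_n^{-3/2}$. So the total is $O(q_k^{-3/2}+\sum_{n\ge k}q_n^{-5/2})=O(q_k^{-3/2})$.

In (ii), $\nu$ varies by $O(1/K)$ between $r_k$ and $r_l$, and $q_k\ge K^2$. Hence
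$$z(r_l)-z(r_k)=\nu(r_k)\big(R_0(r_l)-R_0(r_k)\big)+O\big(K^{-1}(l-k)q_k^{-3/2}\big).$$
By (2.5), $|R_0(r_l)-R_0(r_k)|\ge(l-k)q_l^{-3/2}-O(q_k^{-3/2})$. Take $K$ large. ∎

For irrational $\tau$, let $\beta(\tau)$ be the supremum of the $b$ such that $|\tau-p/q|<q^{-b}$ for infinitely many even fractions. Consecutive convergents are never both odd, so $b=2$ is always admissible. Jaffard's formula [Ja] carries over to $z$.

**Lemma 2.6.** *The Hölder exponent of $z$ at an irrational $\tau$ is $\frac12+\frac1{2\beta(\tau)}$.*

*Proof.* Suppose that $|\tau-p/q|<q^{-b}$, with $p/q$ even and $b\ge2$. Apply Lemma 2.5(ii) with $q_k\asymp q^{b-1}$, $q_k\ge2K^2q$ and $l-k=\lfloor q_k/(Kq)\rfloor$. This gives an increment of size $\gtrsim q^{-(1+b)/2}$ within distance $O(q^{-b})$ of $\tau$, which bounds the exponent from above.

Conversely, let $b>\beta(\tau)$, or put $1/b=0$ if $\beta(\tau)=\infty$. Then $q^{-1}\lesssim|\tau-p/q|^{1/b}$ for all even fractions. Cut $[\tau,\tau+h]$ at the fractions with denominator at most $|h|^{-1/2}$. Each of the at most three pieces $J$ lies in the closure of a chain at some $r=p/q$, with $q_n\gtrsim|h|^{-1/2}$.

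If $r$ is odd, Lemmas 2.1 and 2.5(i) give $\operatorname{osc}_Jz\lesssim|h|^{3/4}$. If $r$ is even, then
$$\operatorname{osc}_Jz\lesssim|h|^{3/4}+\sum_{I_n\subset J}q_n^{-3/2}\lesssim|h|^{3/4}+\int_J\frac{dy}{(q|y-r|)^{1/2}}\lesssim|h|^{3/4}+\frac{q^{-1/2}|h|}{(|h|+|\tau-r|)^{1/2}}\lesssim|h|^{\frac12+\frac1{2b}} .\qquad∎$$

Put $\alpha=\frac12+\frac1{2\beta}$. Since the rationals are countable, Theorem 1.2 is equivalent to
$$\dim_Hz\big(\{\beta(\tau)=\beta\}\big)=\min\Big\{\frac4{1+\beta},\ \frac{2\beta}{3(\beta-1)}\Big\}.\tag{2.6}$$

*Upper bound.* For $\beta=2$, use Theorem 1.1. Otherwise let $2<b<\beta$ and work in a bounded interval. For infinitely many $r=p/q$, the time $\tau$ lies in an interval $I_n$ of a chain at $r$ with $q_n\gtrsim q^{b-1}$. We use two covers.

By (2.1), the images of all these $I_n$ lie in one disc of radius $O(q^{-(1+b)/2})$. The sum $\sum_qq\cdot q^{-(1+b)t/2}$ converges for $t>4/(1+b)$.

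Alternatively, cover the image of each $I_n$ by its own disc of radius $O(q_n^{-3/2})$. For $t>2/3$,
$$\sum_qq\sum_{q_n\gtrsim q^{b-1}}q_n^{-3t/2}\lesssim\sum_qq^{(b-1)(1-3t/2)},$$
which converges for $t>2b/(3(b-1))$. Let $b\to\beta$. This also settles $\beta=\infty$.

*Lower bound.* Let $\beta<\infty$. The states $\xi_0g$ all lie over the origin, so heaviness depends only on the letters. Fix a large $N$, and let $\mathcal C$ be the set of words of length $N$ with at most $2\varepsilon N$ heavy positions. It contains at least half of all words.

Starting from a product $g$ of letters with large $d$, we build a tree with two kinds of steps.

* A *regular step* replaces $g$ by $gw$, with $w\in\mathcal C$.
* An *excursion* replaces $g$ by $g\gamma^{(m)}$, with $A\le m\le A+A/K$ and $A=\lceil d^{\beta-2}\rceil$.

Excursions occur at a very sparse infinite set of generations, or never if $\beta=2$. Each node divides its mass equally among its children.

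All our matrices are products of matrices $\begin{pmatrix}0&1\\1&k\end{pmatrix}$, and $\gamma^{(m)}$ has digits $2m,2$. So the limit points have bounded partial quotients, except for a digit of size $\asymp d^{\beta-2}$ after the even convergent $g0$ at each excursion. Hence they have $\beta(\tau)=\beta$.

Let $B$ be a disc of radius $r=y^{-3/2}$. The mass of $z^{-1}(B)$ is at most the supremum, over branches, of the product of the proportions of children whose image meets $B$.

At a regular step from $d$ to $d'\le y$, Lemma 2.4 bounds this proportion by $(d'/d)^{-2+C\varepsilon}$. At an excursion, the image of the child $m$ lies within $O((dA)^{-3/2})$ of $z(g(1/2m))$. The points $g(1/k)$ form a chain at $g0$. So Lemma 2.5(ii) bounds the proportion by $O(A^{-1}+rd^{3/2}A^{1/2})$.

Let $d\le y$ be the denominator at the last excursion of the branch that starts below $y$. By sparseness, the earlier excursions cost at most $y^\varepsilon$. The product is therefore $O(y^{C\varepsilon})$ times
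$$d^{-2}\min\{1,\,rd^{(1+\beta)/2}\}\quad\text{if }y\le d^{\beta-1},\qquad\qquad d^{-\beta}(y/d^{\beta-1})^{-2}\quad\text{if }y\ge d^{\beta-1}.$$
The logarithm of this bound is piecewise linear in $\log r$, with final slope $4/3$. At the breakpoints $r=d^{-3/2}$, $d^{-(1+\beta)/2}$ and $d^{-3(\beta-1)/2}$, the bound equals $r^t$ with
$$t=\frac43,\qquad t=\frac4{1+\beta},\qquad t=\frac{2\beta}{3(\beta-1)},$$
respectively. If there is no excursion, the product is $O(r^{4/3-C\varepsilon})$. The mass distribution principle gives (2.6). ∎

## 3. Technical results for Section 2

This section proves Proposition 2.2.

### 3.1. Non-degeneracy in $\sigma$

**Lemma 3.1.** *For each $c_0>0$ there is $k\ge2$ such that, for all $\sigma$, $\xi$ and $|u-v|\ge c_0$,*
$$\max_{0\le j\le k}\big|\partial_\sigma^j\operatorname{Re}\big(\Phi_{\sigma,\xi}(u)-\Phi_{\sigma,\xi}(v)\big)\big|\gtrsim_{c_0}\operatorname{dist}(\xi,\Xi_*).$$

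*Proof.* If the gaps between real frequencies tend to infinity, a trigonometric series with these frequencies and square-summable coefficients cannot vanish on an interval unless it is trivial [Ka]. By mollification, the same holds for polynomially bounded coefficients.

After merging repetitions, the frequencies $\pm(n-\lambda)^2/2$ have this property. The merged coefficients of $\theta_\xi$ at nonzero frequencies all vanish only for $\xi\in\Xi_*$. Hence $\operatorname{Re}\theta_\xi$ vanishes on no interval when $\xi\notin\Xi_*$.

On $\Xi_*$, the derivative of $\theta_\xi(t)$ in a direction $(y',\lambda')\ne0$ is
$$2\pi i\zeta\,(y'+\lambda't)\sum_n(-1)^n(n-\tfrac12)\,e\big(-(n-\tfrac12)^2t/2\big).$$
For the same reason, its real part vanishes on no interval.

Put $\chi(t)=t/(1+\sigma t)$ and
$$m_i=\operatorname{Re}\int_v^u(\chi-\chi(u))^4(\chi-\chi(v))^4\,\chi^i\,(1+\sigma t)^{-3/2}\theta_\xi(t)\,dt .$$
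Each $m_i$ is a linear combination, with bounded coefficients, of the $\sigma$-derivatives of order at most $i+8$ in the statement. Termwise integration by parts shows that $m_i$ is $C^2$ in $\xi$, with derivatives continuous in all variables.

Polynomials are dense in $C^1$. So off $\Xi_*$ some $m_i$ is nonzero. On $\Xi_*$, in each transverse direction, some $m_i$ has nonzero derivative. By compactness finitely many $i$ suffice, and the bound follows. ∎

### 3.2. Choice of the system

There are $\asymp L_0^2$ matrices in $SL_2(\mathbb Z)$ with $0<b,c<d$ and $L_0\le d\le2L_0$. The intervals $\gamma[0,1]$ have length $\asymp L_0^{-2}$, and their left endpoints $b/d$ are $\gtrsim L_0^{-2}$ apart. The same holds for the transposes. So a fixed proportion of these matrices have disjoint intervals of both kinds and are congruent to each other modulo $2$.

Let $\mathcal A_0$ be the set of products of six of them. It is contained in $\Gamma_\theta$. Let $k$ be given by Lemma 3.1, with $c_0$ the smallest gap between the intervals of $\mathcal A_0$.

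Take the words of a large fixed length in $\mathcal A_0$ and keep the most popular dyadic range of $d$. This gives a system $\mathcal A$ of arbitrarily large size $L$, with $|\mathcal A|=L^{2\delta}$ and $\delta\ge1-C/\log L_0$. We may assume $0.99\le\delta\le1$. Put $\vartheta=1/\log L$. The order $k$ does not depend on $L$, so we can take $\vartheta$ much smaller than $8^{-k}$.

If $u$ and $v$ have different first letters in $\mathcal A$, remove their common $\mathcal A_0$-prefix using (2.3). The conclusion of Lemma 3.1 then holds for them, with the same $k$ and a constant depending on $\mathcal A$.

Let $\mu^*$ be the law of $\lim\gamma_1^T\cdots\gamma_l^T0$. Let $m$ be Haar measure on $\mathbb T^2$, or the uniform measure on a finite orbit other than $\{(\frac12,\frac12)\}$. In both cases $m$ is ergodic. Let $\mathcal M$ be the set of probability measures on $\Xi$ that project to $m$ and are invariant under every letter. It contains a rotation-invariant measure $\widehat m$.

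Let $f$ be $\Phi$ or $\operatorname{Re}\Phi$, and define heaviness with $f$ in (2.4). When $\xi$ has law $\widetilde m\in\mathcal M$, the variables $\sigma_i$, $\xi_i$ and $\gamma_{i+1}\cdots\gamma_{i+n}$ are independent. The probability $p_n(f,s,\widetilde m)$ that $i$ is heavy does not depend on $i$. We say that $f$ *has exponent $s$* if
$$\sup_{\widetilde m\in\mathcal M}p_n(f,s,\widetilde m)\to0\qquad(n\to\infty).$$
Exponent $0$ holds trivially.

### 3.3. Improving the exponent

**Lemma 3.2.** *Suppose that $f$ has exponent $s$, and that one of the following holds:*

* *$f=\operatorname{Re}\Phi$ and $s\le2/3$;*
* *$f=\Phi$, $s\le4/3$, and $\operatorname{Re}\Phi$ has exponent $2/3$.*

*Then $f$ has exponent $s'-C\vartheta$, where $s'=\min\{s+8^{-k},4\delta/3\}$ and $C$ is absolute.*

*Proof.* Let $(\sigma,\xi,u,v)$ have law $\mu^*\times\widetilde m\times\mu\times\mu$. In the complex case we may take $\widetilde m=\widehat m$. Fix a large $n$ and let $N\to\infty$. Write $a\lessapprox b$ for $a\le C_{\mathcal A,n,m}\,\rho^{-C\vartheta N}b$. Factors $C^N$ are absorbed in this notation.

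*Step 1: good sequences.* Call $u$ *good* for $\xi$ if at most $\vartheta N$ of its first $N$ positions are heavy. In the complex case, require this also for $(\operatorname{Re}\Phi,2/3)$ and each rotation of $\xi$ by an element of a fixed $\rho^n$-net of the circle.

The first requirement fails with probability at most $p_n/\vartheta$. For the others, use the random ergodic theorem. The density of heavy positions is almost surely a function of $\xi$ that is invariant under the letters. The normalized restriction of $\widehat m$ to an invariant set of positive measure belongs to $\mathcal M$, because $m$ is ergodic. So this density is almost surely at most $\sup_{\mathcal M}p_n(\operatorname{Re}\Phi,2/3,\cdot)$, which is less than $\vartheta$.

Consequently $\limsup_N\mathbb P(u\text{ is not good})$ tends to $0$ as $n\to\infty$, uniformly in $\widetilde m$.

*Step 2: counting.* Fix $\sigma$, $\xi$, integers $l\le l'\le N$, a word of length $l$, and a ball of radius $\lessapprox\rho^{l'}$. Consider the extensions of this word to length $l'$ whose cylinder contains a good $u$ with $f_{\sigma,\xi}(u)$ in the ball. Their proportion is
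$$\lessapprox\rho^{(l'-l)s}.\tag{3.1}$$
Indeed, by (2.3), every position that is not heavy is thin, apart from $C\vartheta N+O_n(1)$ positions at the ends. So Lemma 2.3 applies.

In the complex case, the same argument with the nearest direction of the net gives (3.1) for strips of width $\lessapprox\rho^{l'}$, with $2/3$ in place of $s$. These bounds only use the number of heavy positions before $l'$. They remain valid for the tail of a good sequence after $l_0$ letters, if $l'\le N-l_0$.

The cylinders of $\mu^*$ of level $l$ are disjoint, have mass $L^{-2\delta l}$, and have length between $(4L)^{-2l}$ and $L^{-2l}$. Hence
$$\mu^*(I)\lessapprox|I|^\delta\qquad\text{for intervals with }|I|\ge\rho^N.\tag{3.2}$$

*Step 3: pairs with different first letters.* Put $F=f_{\sigma,\xi}(u)-f_{\sigma,\xi}(v)$, and let primes denote derivatives in $\sigma$. We claim that, for $r\ge\rho^N$,
$$\mathbb P\big(u\text{ is good, the first letters differ, }|F|\le r\big)\lessapprox r^{s+8^{-k}}.\tag{3.3}$$
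The proof also applies to tails as in Step 2, when $r\ge\rho^{N-l_0}$. We may assume that $r$ is small.

The states within $r^{8^{-k}/2}$ of $\Xi_*$ have measure $O(r^{8^{-k}})$, and (3.1) handles them. For any other state, Lemma 3.1 gives a least $j\in[1,k]$ with $|F^{(j)}|\ge r^{8^{-j}}$. With $\eta=r^{8^{1-j}}$, we then have
$$|F|,\dots,|F^{(j-1)}|\le\eta,\qquad|F^{(j)}|\ge\eta^{1/8}.\tag{3.4}$$

Fix $j$, $\xi$ and $v$. Partition the values of $u$ into cylinders $J$ of a level $l$ with $\rho^l\asymp\eta^{1/2}$. Partition the values of $\sigma$ into cylinders $\Sigma$ of a level $l^*$ with $L^{-2l^*}\asymp\eta^{1/2}$. Choose $(u_0,\sigma_0)\in J\times\Sigma$.

By (2.3) and integration by parts, each $F^{(i)}$ oscillates by $O(\rho^l)$ on $J$. So for $i<k$,
$$F^{(i)}(u,\sigma)=F^{(i)}(u,\sigma_0)+(\sigma-\sigma_0)F^{(i+1)}(u_0,\sigma_0)+O(\eta)\quad\text{on }J\times\Sigma.\tag{3.5}$$
We bound four successive probabilities.

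1. Only those $J\times\Sigma$ matter on which $|F|\lesssim\eta^{1/2}$ and for which $J$ contains a good point. By (3.1), their total mass is $\lessapprox\eta^{s/2}$.

2. Divide $J$ into cylinders $J'$ of a level $l'$ with $\rho^{l'}\asymp\eta$, and use (3.5) with $i=0$.
   - If $j\ge2$, then $|F'(u_0,\sigma_0)|\lesssim\eta^{1/2}$. So $f_{\sigma_0,\xi}(u)$ lies in a fixed ball of radius $O(\eta)$, and the proportion of relevant $J'$ is $\lessapprox\eta^{s/2}$.
   - If $j=1$ and $f=\Phi$, it lies in a fixed strip of width $O(\eta)$, and the proportion is $\lessapprox\eta^{1/3}$.
   - If $j=1$ and $f=\operatorname{Re}\Phi$, we use the bound $1$.

   By the assumptions on $s$, the proportion is $\lessapprox\eta^{s/2-1/3}$ in every case.

3. Given $J'$, use (3.4) and (3.5) with $i=j-1$. They confine $\sigma$ to an interval of length $O(\eta^{7/8})$. By (3.2), its relative mass in $\Sigma$ is $\lessapprox\eta^{3\delta/8}$.

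4. Given $J'$ and $\sigma$, the probability that $u$ is good and $|F|\le r$ is $\lessapprox(r/\eta)^s$.

If $j=1$, then $\eta=r$ and the product is $\lessapprox r^{s+3\delta/8-1/3}\le r^{s+0.03}$. If $j\ge2$, the product is $\lessapprox r^s\eta^{3\delta/8}$. Both bounds are at most $r^{s+8^{-k}}$, which proves (3.3).

*Step 4: all pairs.* Suppose that $u$ and $v$ share exactly a word $w$ of length $l_0\le N$. This contributes a factor $|\mathcal A|^{-l_0}=\rho^{4\delta l_0/3}$. Since $w$ is uniform and $\widetilde m$ is invariant, $(w^T\sigma,\xi w)$ again has law $\mu^*\times\widetilde m$. By (2.3) and (3.3),
$$\mathbb P\big(u\text{ is good},\ |F|\le N^2\rho^N\big)\lessapprox\rho^{4\delta N/3}+\sum_{l_0\le N}\rho^{4\delta l_0/3}\rho^{(N-l_0)(s+8^{-k})}\lessapprox\rho^{Ns'}.\tag{3.6}$$

*Step 5: conclusion.* Let $s''=s'-C'\vartheta$, with $C'$ a large absolute constant. For fixed $\sigma$ and $\xi$, let $B(v)$ be the set of $u$ with $|F|\le N^2\rho^N$. Replacing words by points of their cylinders, we see that
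$$p_N(f,s'',\widetilde m)\le\mathbb P\big(\mu(B(v))>\rho^{Ns''}\big).$$

By the Besicovitch covering theorem applied to $(f_{\sigma,\xi})_*\mu$, the probability that less than half of $B(v)$ is good is $O(\mathbb P(u\text{ is not good}))$. By (3.6) and Markov's inequality, the probability that the good part of $B(v)$ has mass above $\rho^{Ns''}/2$ tends to $0$. All bounds are uniform in $\widetilde m$. Let $N\to\infty$ and then $n\to\infty$. ∎

### 3.4. Proof of Proposition 2.2

Choose $L_0$ so that $1-\delta$ is much smaller than $\varepsilon$. Then choose $L$ so that $C\vartheta$ is much smaller than both $8^{-k}$ and $\varepsilon$. Finitely many applications of Lemma 3.2 give exponent $2/3$ for $\operatorname{Re}\Phi$. Finitely many more give exponent $4\delta/3-C\vartheta\ge4/3-\varepsilon$ for $\Phi$.

We now use the following theorem of Benoist and Quint [BQ]. If a finite subset of $SL_2(\mathbb Z)$ generates a Zariski dense semigroup, then the random walk on $\mathbb T^2$ started at any irrational point almost surely equidistributes for Haar measure. From a rational point, it almost surely equidistributes on the finite orbit. Our letters include hyperbolic matrices with no common fixed point, so the theorem applies. Let $m$ be the limit measure for the given $\xi$.

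Let $h$ be the probability that position $n$ is heavy, as a function of the starting point in $\mathbb T^2$. It is upper semicontinuous, and $\int h\,dm=p_n(\Phi,4/3-\varepsilon,\widehat m)$. By the law of large numbers for bounded martingale differences, the upper density of heavy positions is almost surely $\limsup\frac1N\sum_{i\le N}h(\xi_i)$. This is at most $\int h\,dm$, which is below $\varepsilon$ for large $n$. ∎

## 4. A pair of difference equations

In this section $c_1c_2=1$, $c=\max(c_1,c_2)$ and $0<s\le1/(4c)$. Put
$$a_i=e^{-\pi sc_i},\qquad b_i=\sqrt{1-a_i^2},\qquad F^*(u)=e(u^2/2)\overline{F(\bar u)} .$$
Consider, for both signs,
$$\begin{aligned}A(u\pm c_1)&=a_1A(u)+b_1e(\pm c_1u/2)B(u),\\A(u\pm c_2)&=a_2A(u)-b_2e(\pm c_2u/2)B^*(u).\end{aligned}\tag{4.1}$$

**Lemma 4.1.** *System (4.1) has an even entire solution of finite order with $|A|^2+|B|^2=1$ on $\mathbb R$. For $s$ below an absolute constant, there are such solutions with either of the following properties.*

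*(i) $|A'|+|B'|\lesssim1$ on $[-\frac12,\frac12]$, and*
$$|B(u)|\lesssim\frac{\sqrt{sc}}{\max(1,\,c/2-|u|)}\qquad\text{for real }|u|\le\frac{c_1+c_2}2 .$$

*(ii) If $c\le2$, then $A=A^0+O(s)$ and $B=\sqrt s\,B^0+O(s^{3/2})$ in $C^2[-2,2]$. Here $A^0$ is a unimodular constant, $B^0$ is uniformly bounded in $C^2$, and both are independent of $s$.*

*Proof.* Exchanging $c_1$ with $c_2$ and $B$ with $-B^*$ preserves (4.1), so assume $c=c_1$.

*Step 1: a Blaschke product.* Let $z$ run over the numbers $(m+\frac12)c_1+(n+\frac12)c_2$ with $m,n\ge0$, and set
$$P(\xi)=\prod_z\frac{1-\xi^2/(z+is/2)^2}{1-\xi^2/(z-is/2)^2}.$$
This is a normalized quotient of double sine functions. Each factor is at distance
$$\frac{2sz|\xi|^2}{|z+is/2|^2\,|(z-is/2)^2-\xi^2|}$$
from $1$, and $\sum z^{-3}\lesssim1$. Telescoping in one index and using the product for the cosine, we get
$$\frac{P(\xi+c_i/2)}{P(\xi-c_i/2)}=\frac{k_i(\xi)}{k_i(-\xi)},\qquad k_i(\xi)=e^{i\pi c_i\xi}+a_ie^{-i\pi c_i\xi}=2\sqrt{a_i}\cos\pi c_i\Big(\xi-\frac{is}2\Big).\tag{4.2}$$

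Let $\Lambda=e^{i\pi/4}\mathbb R$ and $\Omega=\Lambda+[-c/2,c/2]$. We claim that $|P|\lesssim1$ on $\Omega$. Where $\operatorname{Im}\xi^2\ge0$, every factor has modulus at most $1$. The other points are $\xi=\pm(x-iy)$ with $x,y>0$ and $x+y\le c/2$. There,
$$\log|P(\xi)|\le\sum_z\frac{4sxy}{z\,(z-c/2+y)^2}\lesssim sc,$$
as one sees by treating $m=0$ and $m\ge1$ separately. Moreover, $P=1+O(s|\xi|^2)$ on $\Lambda$, and on all of $\Omega$ if $c\le2$.

*Step 2: a complex solution.* Put
$$\mathcal Gf(u)=e^{-i\pi/4}\int_\Lambda e\big((\xi-u)^2/2\big)f(\xi)\,d\xi,$$
so that $\mathcal G1=1$, and define
$$A_0=\mathcal GP,\qquad B_i=b_i\,e(c_i^2/8)\,\mathcal G\Big[\frac{P(\xi+c_i/2)}{k_i(\xi)}\Big].$$
These are entire of finite order, and they are even by (4.2). Also $A_0\not\equiv0$, by injectivity of the Fourier transform. Introduce the operators
$$L_i^\pm F=\frac{e(\mp c_iu/2)}{b_i}\big(F(u\pm c_i)-a_iF(u)\big),\qquad N_i^\pm F=\frac{e(\mp c_iu/2)}{b_i}\big(F(u\pm c_i)+a_iF(u)\big).$$
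Shifting the contour by $\pm c_i/2$ inside $\Omega$ gives
$$b_iL_i^+A_0=e(c_i^2/8)\,\mathcal G\big[e(-c_i\xi/2)\big(P(\xi+c_i/2)-a_iP(\xi-c_i/2)\big)\big].$$
By (4.2), this says that $L_i^+A_0=B_i$. By evenness, $L_i^-A_0=B_i$ too.

*Step 3: the reality condition.* Since $c_1c_2=1$, expanding shows that $N_2^\epsilon L_1^{\epsilon'}=N_1^{\epsilon'}L_2^\epsilon$ for all signs $\epsilon,\epsilon'$. Hence
$$D=N_2^\pm B_1=N_1^\pm B_2$$
is a single even function.

In general, if $D=N_i^\pm F$ for both signs, eliminating $F(u\pm c_i)$ gives
$$b_iF(u)=e\big(\mp c_i(u\pm c_i)/2\big)D(u\pm c_i)-a_ie(\pm c_iu/2)D(u).$$
This says that $F^*=L_i^\pm D^*$. So $L_1^\pm D^*=B_2^*$ and $L_2^\pm D^*=B_1^*$. For any unimodular $\zeta$, it follows that
$$A=\zeta A_0-\bar\zeta D^*,\qquad B=\zeta B_1-\bar\zeta B_2^*$$
solve (4.1).

The two signs in each line of (4.1) show that $|A|^2+|B|^2$ has periods $c_1$ and $c_2$ on $\mathbb R$. It is therefore constant when $c_1^2$ is irrational, and in general by continuity in $c_1$. At any given real point, a suitable $\zeta$ makes $|A|\ge|A_0|$. So the constant can be made nonzero, and we normalize it to $1$.

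*Step 4: estimates.* For small $s$ we have $A_0(0)=1+O(s)$, so the normalizing factor can be taken bounded. Note that $b_i\asymp\sqrt{sc_i}$, and that $|k_i(\xi)|\gtrsim e^{\pi c_i|\operatorname{Im}\xi|}$ on $\Lambda$.

Let $u$ be as in (i) and put $\Delta=\max(1,c/2-|u|)$. Then
$$|B_1(u)|\lesssim b_1\int_{\mathbb R}e^{-\pi r^2-\sqrt2\pi(c/2-|u|)|r|}\,dr\lesssim\frac{\sqrt{sc}}\Delta .$$
For $B_2$, move the contour to $u_1+\Lambda$, where $u_1$ is the point closest to $u$ with $|u_1|\le\max(0,c/2-1)$. On this line $P(\xi+c_2/2)$ is bounded and $|k_2|\gtrsim c_2\Delta$. Hence $|B_2(u)|\lesssim b_2/(c_2\Delta)\lesssim\sqrt{sc}/\Delta$.

For complex $|u|\le2$ we have $|A_0|,|B_2|\lesssim1$ and $|B_1|\lesssim b_1c_2$. So $|D|\lesssim b_1c_2/b_2\lesssim1$ for $|u|\le1$. Cauchy's estimates complete the proof of (i).

If $c\le2$, the functions $A_0$, $B_i/\sqrt s$ and $D$ converge as $s\to0$, with error $O(s)$ on compact subsets of $\mathbb C$. The limit of $A_0$ is $1$. Since $L_i^+D^*=O(\sqrt s)$, the limit of $D^*$ has periods $c_1$ and $c_2$, so it is constant, as above. Choose $\zeta$, independently of $s$, so that the limit of $A$ has modulus at least $1$. Normalizing gives (ii). ∎

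## 5. The evolution between rational times

This section proves Proposition 1.3.

### 5.1. The polygons

Identify $\mathbb R^3$ with the imaginary quaternions, so that $a\times b=\frac12(ab-ba)$. Write quaternions as $z+w\mathbf j$, with $z,w\in\mathbb C$ and $\mathbf jz=\bar z\mathbf j$. We call $z$ the complex part.

At $\tau=p/q$, the evaluation of Gauss sums gives
$$\psi(\cdot,\tau)=q^{-1/2}\sum_{qy\in\mathbb Z+pq/2}\omega(y)\,\delta_y,\qquad|\omega|=1 .$$
The function $\omega$ is even and $1$-periodic. The Galilean symmetry of $\psi$ gives
$$\omega(y+n\tau)=e(ny+n^2\tau/2)\,\omega(y),\qquad n\in\mathbb Z.\tag{5.1}$$

Put $a=e^{-\pi\kappa/q}$ and $b=\sqrt{1-a^2}$. A *frame at time $\tau$* is a unit quaternion $G(x,\lambda)$ such that $G_x=i\pi\lambda G$ between the corners $y$, and
$$G(y+,\lambda)=\big(a+b\,\omega(y)\mathbf j\big)\,G(y-,\lambda).$$
Sym's formula
$$X=\pi^{-1}G^{-1}G_\lambda\big|_{\lambda=0},\qquad T=G^{-1}iG\big|_{\lambda=0}$$
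gives the polygon of [HV1]. Its sides have length $1/q$, its turning angle is $2\arccos a$, and its torsion is given by the phases $\omega$.

Let $C$ be the jump at $x=0$, or $C=1$ if there is no corner there, and write $\widehat G(\lambda)=C^{1/2}G(0-,\lambda)$. At time $0$ we take the frame $G_0$ with $\widehat G_0=1$, which gives the regular polygon. It satisfies
$$G_0(x+1,\lambda)=G_0(x,\lambda)H(\lambda),\qquad H=C^{1/2}e^{i\pi\lambda}C^{1/2},\qquad\operatorname{Re}H=\cos(\pi/M)\cos\pi\lambda .$$

### 5.2. Passing to a neighbour

Let $\tau=p/q<\tau'=p'/q'$ be neighbours, and put $h=1/(qq')$. Primes refer to time $\tau'$. Take $A,B$ from Lemma 4.1 with
$$c_1=\sqrt{q'/q},\qquad c_2=\sqrt{q/q'},\qquad s=\kappa\sqrt h,$$
so that $a_1=a$ and $a_2=a'$.

Let $m$ and $m'$ be the parameters of midpoints of sides at the two times, and put $\lambda_0=(m'-m)/h$. Use (5.1) with $1/q=p'-q'\tau$ and $1/q'=q\tau'-p$. The quotients of the phases at the two ends of these sides are
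$$e(p'q'/2-q'm)=-e(\lambda_0/q),\qquad e(qm'+pq/2)=-e(\lambda_0/q').$$
So there are unimodular $w,w'$ with
$$\omega\Big(m\pm\frac1{2q}\Big)=\pm w\,e\Big(\pm\frac{\lambda_0}{2q}\Big),\qquad\omega'\Big(m'\pm\frac1{2q'}\Big)=\pm w'e\Big(\pm\frac{\lambda_0}{2q'}\Big).$$

Advancing $m'$ by one side changes $(\lambda_0,w,w')$ into $(\lambda_0+q,\,-w,\,-w'e(\frac{\lambda_0}{q'}+\frac q{2q'}))$. Advancing $m$ changes it into $(\lambda_0-q',\,-w\,e(\frac{\lambda_0}q-\frac{q'}{2q}),\,-w')$. Therefore
$$w'/w=\eta^2e(\lambda_0^2h/2)$$
for a constant $\eta$ independent of $m$ and $m'$. Define
$$U(m',m;\lambda)=\eta\,e^{i\pi(\lambda(m'-m)-\lambda^2h/2)}\big(A(u)+wB(u)\mathbf j\big),\qquad u=\sqrt h\,(\lambda-\lambda_0).$$

A frame passes from $m$ to $m\pm1/q$ through left multiplication by $S_\pm=ae^{\pm i\pi\lambda/q}+bw\,e(\pm\lambda_0/2q)\mathbf j$, and likewise at time $\tau'$. We claim that
$$U(m',m\pm1/q)=U(m',m)S_\pm^{-1},\qquad U(m'\pm1/q',m)=S'_\pm U(m',m).\tag{5.2}$$

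In the first identity $u$ becomes $u\pm c_1$, and in the second it becomes $u\mp c_2$. Their complex parts are exactly the two lines of (4.1). So the defect of the first identity with sign $+$ has the form $\xi\mathbf j$. The defect of the reverse step is then $-\xi\mathbf jS_+$, whose complex part has modulus $b|\xi|$. Hence $\xi=0$. The second identity is treated in the same way.

For $x$ in both sides, put
$$U(x,\lambda)=e^{i\pi\lambda(x-m')}U(m',m;\lambda)\,e^{-i\pi\lambda(x-m)}=\eta\,e^{-i\pi\lambda^2h/2}\big(A(u)+e(\lambda(x-m))\,wB(u)\mathbf j\big).\tag{5.3}$$
By (5.2), $G\mapsto UG$ takes frames at time $\tau$ to frames at time $\tau'$.

The function $U$ is $1$-periodic in $x$. Evenness of $A$, $B$ and $\omega$, together with (5.1), gives
$$U(-x,-\lambda)=iU(x,\lambda)i^{-1},\tag{5.4}$$
$$U(m'+\tau',m+\tau;\lambda+1)=e^{i\pi(m'+\tau'/2)}\,U(m',m;\lambda)\,e^{-i\pi(m+\tau/2)}.\tag{5.5}$$
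We define $G_\tau$ for rational $\tau$ by transporting $G_0$ along a path of neighbours.

**Lemma 5.1.** *Up to sign, $G_\tau$ does not depend on the path or on the solutions chosen in Lemma 4.1.*

*Proof.* A closed path turns $G_0$ into $G_0K(\lambda)$. By periodicity in $x$, $K$ commutes with $H$. So $K=k_0+k_1\operatorname{Im}H$ with real $k_0,k_1$, and
$$k_0^2+k_1^2\big(1-\cos^2(\pi/M)\cos^2\pi\lambda\big)=1.\tag{5.6}$$
The function $k_0$ extends to an entire function of finite order, and $k_1$ to a meromorphic function.

By (5.5), $k_0$ is $1$-periodic. By (5.4) and $H(-\lambda)=iH(\lambda)^{-1}i^{-1}$, $k_0$ is even and $k_1$ is odd. On the imaginary axis, then, $k_0$ is real and $k_1$ is imaginary. So (5.6) gives $|k_0(iy)|\le1$ for large $|y|$.

The Phragmén–Lindelöf principle in the strip $0\le\operatorname{Re}\lambda\le1$ shows that $k_0$ is bounded, hence constant. Since $k_1(0)=0$, we get $k_0=\pm1$ and $k_1=0$. ∎

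This defines $X$ at all rational times. Every $G_\tau$ has monodromy $H$ and the reflection symmetry (5.4). So every polygon is closed and has the symmetries of the initial one. For neighbours,
$$X(x,\tau')-X(x,\tau)=\pi^{-1}G_\tau^{-1}U^{-1}U_\lambda G_\tau\big|_{\lambda=0}.\tag{5.7}$$

### 5.3. The increments

Only finitely many pairs $(q,q')$ have $s$ above the threshold of Lemma 4.1, and they only affect the constants. At $\lambda=0$ we have $|u|\le(c_1+c_2)/2$ in (5.3), and $|T'-T|\le2|B(u)|$. Since $sc=\kappa/\min(q,q')$, Lemma 4.1(i) gives Proposition 1.3(a).

Now let $q/4\le q'\le4q$. Lemma 4.1(ii) gives
$$U=E+O(s)+\big(\sqrt\kappa\,F+O(s^{3/2})\big)\mathbf j,\qquad E=\eta A^0e^{-i\pi\lambda^2h/2}.\tag{5.8}$$
Here the errors are complex, $\sqrt\kappa\,F=O(\sqrt s)$, and $F$ is independent of $\kappa$. Each of the first two $\lambda$-derivatives at $0$ gains a factor $\sqrt h$.

To identify $F$, note that Section 5.2 works for any small $\kappa>0$. Letting $\kappa\to0$ in the equations for the frames yields
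$$F_x=2\pi i\lambda F+\sqrt{2\pi}\,\big(\overline E\,\psi(x,\tau')-E\,\psi(x,\tau)\big).$$
Integrating over a period at $\lambda=0$ shows that $\eta A^0$ is real. We choose the sign of $\eta$ so that $\eta A^0=1$. The Fourier coefficients of $F$ are then
$$\sqrt{2\pi}\;\frac{\overline E\,e(-n^2\tau'/2)-E\,e(-n^2\tau/2)}{2\pi i(n-\lambda)} .$$
The jumps of $F$ have zero $\lambda$-derivative at $0$, so $F_\lambda(\cdot,0)$ is continuous. Differentiating the coefficients gives
$$F_\lambda(x,0)=-\sqrt{\pi/2}\,\big(R_x(\tau')-R_x(\tau)\big).$$
Together with (5.7) and (5.8), this proves (b), with $\mathcal N\zeta=-G_\tau^{-1}\zeta\mathbf jG_\tau$ evaluated at $(x-,0)$.

For (c), the reflection symmetry shows that $\widehat G_\tau(0)$ is complex and that $X(0,\tau)\in\mathbb C\mathbf j$. Define $z$ and $\nu$ by
$$X(0,\tau)=-\ell z(\tau)\mathbf j,\qquad\nu(\tau)=\widehat G_\tau(0)^{-2}.$$
The passage between the two times is $\widehat U=C'^{1/2}U(0-,\cdot)\,C^{-1/2}$. By symmetry, $\widehat U(0)\in\mathbb C$ and $\widehat U_\lambda(0)\in\mathbb C\mathbf j$. Both $C^{1/2}$ and $C'^{1/2}$ have the form $1+O(s)+O(\sqrt s)\mathbf j$. So (5.8) gives
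$$\widehat U(0)=1+O(s),\qquad\widehat U_\lambda(0)=\big(\sqrt\kappa\,F_\lambda(0,0)+O(s^{3/2}\sqrt h)\big)\mathbf j .$$
Since $s\asymp q^{-1}\asymp\sqrt h$, this proves (c).

### 5.4. Continuity and the weak formulation

Fix a rational $r$, and let $r_n\to r$ along a chain. Then $c\to\infty$ while $sc$ stays fixed.

If $x$ is interior to a side at time $r$, then $c/2-|u|\to\infty$ in (5.3). So Lemma 4.1(i) gives $T(x,r_n)\to T(x,r)$. If $x$ is the midpoint of that side, then $|u|\le1/2$. The derivative bound in Lemma 4.1(i) and (5.7) then give $X(x,r_n)\to X(x,r)$. Hence $X(\cdot,r_n)\to X(\cdot,r)$ uniformly.

The proof of Lemma 2.1 now applies to rational times. With (2.1), it shows that $X$ extends continuously to all real times. At an irrational time, the tangents converge uniformly along the nested balanced intervals containing it. So $|X_x|=1$ at all times, and $\tau\mapsto T(\cdot,\tau)$ is continuous in $L^2$.

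It remains to prove (1.1). Let $[\tau,\tau']$ be balanced, and put $\Delta=X(\cdot,\tau')-X(\cdot,\tau)$. Consider
$$Y(x,\lambda)=G_\tau(x,0)^{-1}U(x,0)^{-1}U(x,\lambda)G_\tau(x,0)=1+\pi\lambda\Delta+(\pi\lambda)^2Y_2+\cdots.$$
This function is continuous and $M$-periodic in $x$, and it satisfies $Y_x=\pi\lambda(T'Y-YT)$. Comparing the terms in $\lambda^2$, and using (5.8), we get
$$\partial_x\operatorname{Im}Y_2=-\Delta\times(T+T'),\qquad Y_2=-\frac h{2\pi}T+O(h^{5/4}).$$

Let $W=\operatorname{curl}V$. By Stokes' theorem and $|\Delta|\lesssim h^{3/4}$, the increment of $\oint V(X)\cdot T\,dx$ between $\tau$ and $\tau'$ is
$$\oint W(X)\cdot\Big(\Delta\times\frac{T+T'}2\Big)dx+O(h^{3/2})=-\frac h{4\pi}\oint\big(DW(X)T\big)\cdot T\,dx+O(h^{5/4}).$$
By Lemma 2.1, the continuous function
$$\Psi(\tau)=\oint V(X)\cdot T\,dx+\frac1{4\pi}\int_0^\tau\oint\big(DW(X)T\big)\cdot T\,dx\,d\tau'$$
therefore has increment $O(|I|\,Q(I)^{-1/2})$ on every balanced interval $I$.

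This increment is the sum of the increments on the children of $I$. Subdividing repeatedly shows that it is zero. So $\Psi$ is constant, which is (1.1). ∎

**Remark 5.2.** Suppose that $X+v(\tau)\mathbf j$ also solves (1.1). A test field with curl $\mathbf j$ near the curves shows that the signed area of the projection along $\mathbf j$ is a constant $\mathfrak a$, which is nonzero. Next take the curl at a point $Z$ to be $3(Z\cdot\mathbf j)\mathbf j-Z$. The translation changes the circulation by $2v\mathfrak a$ and leaves the right side of (1.1) unchanged. So $v$ is constant.

## References

[BENV] V. Banica, D. Eceizabarrena, A. R. Nahmod, L. Vega, *Multifractality and intermittency in the limit evolution of polygonal vortex filaments*, arXiv:2309.08114.

[BV] V. Banica, L. Vega, *Riemann's non-differentiable function and the binormal curvature flow*, Arch. Ration. Mech. Anal. 244 (2022).

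[BQ] Y. Benoist, J.-F. Quint, *Stationary measures and invariant subsets of homogeneous spaces (III)*, Ann. of Math. 178 (2013).

[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011).

[CC] F. Chamizo, A. Córdoba, *Differentiability and dimension of some fractal Fourier series*, Adv. Math. 142 (1999).

[CH] F. Chamizo, F. de la Hoz, *Regular polygonal vortex filament evolution and exponential sums*, arXiv:2403.17758.

[Du] J. J. Duistermaat, *Selfsimilarity of "Riemann's nondifferentiable function"*, Nieuw Arch. Wisk. 9 (1991).

[E] D. Eceizabarrena, *On the Hausdorff dimension of Riemann's non-differentiable function*, Trans. Amer. Math. Soc. 374 (2021).

[FK] A. Fedotov, F. Klopp, *An exact renormalization formula for Gaussian exponential sums and applications*, Amer. J. Math. 134 (2012).

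[HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

[HV1] F. de la Hoz, L. Vega, *Vortex filament equation for a regular polygon*, Nonlinearity 27 (2014).

[HV2] F. de la Hoz, L. Vega, *On the relationship between the one-corner problem and the M-corner problem for the vortex filament equation*, J. Nonlinear Sci. 28 (2018).

[Ja] S. Jaffard, *The spectrum of singularities of Riemann's function*, Rev. Mat. Iberoamericana 12 (1996).

[JS] R. L. Jerrard, D. Smets, *On the motion of a curve by its binormal curvature*, J. Eur. Math. Soc. 17 (2015).

[Jin] X. Jin, *The graph, range and level set singularity spectra of b-adic independent cascade function*, arXiv:0911.1289.

[Ka] J.-P. Kahane, *Pseudo-périodicité et séries de Fourier lacunaires*, Ann. Sci. École Norm. Sup. 79 (1962).

[LLZ] C.-K. Lai, K.-S. Lau, P.-F. Zhang, *Hausdorff dimension of images and graphs of some random complex series*, arXiv:2603.05986.

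[Li] M. Lind, *On the p-variation of Riemann's "nondifferentiable" function*, arXiv:2608.21146.

[Ma] J. Marklof, *Pair correlation densities of inhomogeneous quadratic forms*, Ann. of Math. 158 (2003).

[PS] Y. Peres, W. Schlag, *Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions*, Duke Math. J. 102 (2000).

[RS] H. Ren, W. Shen, *A dichotomy for the Weierstrass-type functions*, Invent. Math. 226 (2021).

[Ru] S. N. M. Ruijsenaars, *First order analytic difference equations and integrable quantum systems*, J. Math. Phys. 38 (1997).

[Sy] A. Sym, *Soliton surfaces and their applications*, Lecture Notes in Physics 239, Springer, 1985.
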